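# Complete mode locking for Brownian diffeomorphisms of the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random circle diffeomorphisms whose logarithmic derivative is a Brownian bridge, that is, samples of the Malliavin–Shavgulidze measures. We prove that they are almost surely Morse–Smale, whatever the variance. Irrational rotation numbers, and Denjoy counterexamples with them, therefore have probability zero. This answers a question left open by Triestino.

The proof has two halves. In any uniformly increasing family of circle homeomorphisms, almost every map has a periodic orbit or an absolutely continuous invariant measure. For the random map the second alternative is impossible, because the derivative along an orbit adds up delayed copies of one Brownian path, and these fluctuate independently. The same scheme gives complete mode locking for maps with any finite, nonzero number of break points.

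**Contents.** 1. Introduction. 2. Preliminaries. 3. The derivative of the rotation number. 4. Norris' argument: locking by Gaussian noise.

## 1. Introduction

Fix $\sigma>0$ and write $\mathbb T=\mathbb R/\mathbb Z$. Let $B$ be a standard Brownian bridge, extended periodically, and let $\lambda$ be an independent uniform variable on $[0,1]$. Our object is the random diffeomorphism

$$
f(x)=\lambda+\frac{\int_0^x e^{\sigma B_y}\,dy}{\int_0^1 e^{\sigma B_y}\,dy}\pmod 1 . \tag{1.1}
$$

Its law $\mathbb P$ is the Malliavin–Shavgulidze measure [Sh78, MM91]. Being quasi-invariant under smooth left translations, it serves as a substitute for Haar measure on the diffeomorphism group. We ask whether $f$ has a periodic orbit with probability one.

For a smooth function in place of $B$, the answer is no. By the theorems of Arnold [Ar61] and Herman [He77], a set of values of $\lambda$ of positive measure gives a map conjugate to an irrational rotation. The map (1.1), however, is $C^{1+\alpha}$ only for $\alpha<1/2$, and $\log f'$ has infinite variation. Neither KAM theory nor Denjoy's distortion estimates apply.

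Our starting point is the chain rule:

$$
\log (f^n)'(x)=\sigma\sum_{k=0}^{n-1}B_{f^k(x)}-n\log\int_0^1e^{\sigma B_y}\,dy . \tag{1.2}
$$

The same path is read at $n$ shifted places, as in a stochastic equation with $n$ delays.

**Literature review:** The dynamics of (1.1) was studied by Triestino [Tr14]. He showed that periodic orbits, when present, are almost surely hyperbolic. He left open the probability of an irrational rotation number, and we know of no later work that determines it.

For deterministic families $F+\lambda$, Tsujii [Ts92] proved that if $F$ is a $C^2$ diffeomorphism, then the rotation number is rational or Diophantine for almost every $\lambda$. *Complete mode locking* means that it is rational for almost every $\lambda$. This was proved by Świątek [Sw88] for critical circle maps and by Khanin and Vul [KV91] for maps with one break. Khmelev [Kh05] treated a class of maps with several breaks. Ghazouani [Gh21] showed that almost every piecewise affine homeomorphism with two breaks is Morse–Smale. All these classes enjoy a priori distortion bounds.

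The idea that we import comes from the work of Chhaibi and Ekren [CE16] on Hörmander's theorem for delay equations. They observed that a Brownian motion and its delays act as independent noises on windows shorter than the gaps between the delays. With the pathwise Norris lemma of [HP13], this prevents the delayed copies from cancelling, even against anticipating coefficients.

**Contributions of the paper:** We prove that $f$ is almost surely Morse–Smale, for every $\sigma>0$. Three further points may be of separate use.

- We obtain a non-cancellation lemma for the delayed copies in (1.2). The estimates of [CE16] cannot be quoted, since our delays depend on the whole path and their number diverges. An anticipating change of variables replaces them.
- We prove a dichotomy for families of circle homeomorphisms with no smoothness assumption. It is an analogue of the theorems of Kotani [Ko84] and Deift–Simon [DS83] for Schrödinger cocycles, and it extends Tsujii's theorem to homeomorphisms.
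- We deduce complete mode locking for piecewise $C^2$ maps with breaks, with no condition on the number or sizes of the breaks.

### 1.1. Setting and main statement

Lebesgue measure is denoted by $|\cdot|$ and the distance to the nearest integer by $\|\cdot\|$. All circle maps preserve orientation. The group $\mathcal D$ of $C^1$ diffeomorphisms of $\mathbb T$ is a Polish space for the distance

$$
d(f,g)=\|f(0)-g(0)\|+\sup|\log f'-\log g'| .
$$

**Definition 1.1.** A map $f\in\mathcal D$ is *Morse–Smale* if it has a periodic point and $(f^q)'(x)\ne1$ whenever $q\ge1$ and $f^q(x)=x$.

The deterministic half of the paper concerns the following families.

**Assumption 1.2** (The monotonicity assumption). The maps $F_\lambda:\mathbb R\to\mathbb R$, indexed by a compact interval $I$, are lifts of circle homeomorphisms. They are jointly continuous in $(\lambda,x)$, and

$$
F_{\lambda'}(x)-F_\lambda(x)\ge\lambda'-\lambda\qquad\text{for all }\lambda'\ge\lambda\text{ and }x\in\mathbb R .
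$$

We write $\rho(\lambda)$ for the rotation number of $F_\lambda$ and set $A=\{\lambda\in I:\rho(\lambda)\notin\mathbb Q\}$. For $\lambda\in A$, the unique invariant probability measure is denoted by $\mu_\lambda$.

The first theorem below is the main result, and the second is its deterministic ingredient.

**Theorem 1.3.** *For every $\sigma>0$, the diffeomorphism (1.1) is almost surely Morse–Smale. In particular, its rotation number is almost surely rational.*

**Theorem 1.4.** *Under Assumption 1.2, for almost every $\lambda\in A$ the measure $\mu_\lambda$ has a density $h_\lambda$, and*

$$
1\le\int_{\mathbb T}h_\lambda(x)^2\,dx\le\rho'(\lambda)<\infty . \tag{1.3}
$$

*Moreover, for every Borel set $N\subset\mathbb R$,*

$$
|\{\lambda\in A:\rho(\lambda)\in N\}|\le|N\cap\rho(I)| . \tag{1.4}
$$

*Idea of proof.* The difference $\rho(\lambda')-\rho(\lambda)$ is the rate at which orbits of one map overtake orbits of the other. This bounds the mass that $\mu_\lambda(dx)\,d\lambda$ gives to small cones in the plane. A covering argument turns the bound into absolute continuity.

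Suppose now that $f$ has an invariant density $h$. Then (1.2) equals $\log h(x)-\log h(f^n(x))$, and the empirical distribution of these numbers converges. But the first $n$ points of the orbit are typically at distance of order $1/n$ from each other. On disjoint windows of that size the copies of $B$ can be moved separately. Raising each of them by $1/n$, without moving the orbit, has Cameron–Martin cost of order $1/n$ per window. So at bounded total cost we change (1.2) by a quantity of order one, while hardly changing $f$. This is incompatible with convergence. $\square$

### 1.2. Examples

#### 1.2.1. The Schwarzian field theory

The measure of the Schwarzian field theory [BLW24] is, up to a constant factor, $\exp\big(2\pi^2\sigma^{-2}\int f'^2\big)\,\mathbb P(df)$. It has the same null sets as $\mathbb P$, so it is also carried by Morse–Smale maps.

#### 1.2.2. Critical circle maps

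Smooth critical circle maps with irrational rotation number have singular invariant measures [GS93]. Theorem 1.4 then gives $|A|=0$, which recovers the conclusion of [Sw88] for families $F+\lambda$.

#### 1.2.3. Break points

A jump of $\log F'$ can play the role of Brownian roughness.

**Theorem 1.5.** *Let $F$ lift a circle homeomorphism which is $C^2$, with positive derivative, on each of finitely many closed arcs covering $\mathbb T$. Suppose that $F'$ has at least one discontinuity, called a break. Then for almost every $\lambda$ the map $F+\lambda$ has a periodic orbit, and all its periodic orbits avoid the breaks and are hyperbolic.*

Parametrize the piecewise affine homeomorphisms with $d$ breaks by the breaks and their images. Adding $\lambda$ translates all the images. By Fubini's theorem, almost every such map is Morse–Smale in the sense just stated. This extends the theorem of [Gh21] from $d=2$ to every $d\ge2$.

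### 1.3. Structure of the paper

Section 2 recalls the classical tools and establishes the change of variables. Section 3 is deterministic and proves Theorem 1.4. Section 4 contains the non-cancellation lemma and the proofs of Theorems 1.3 and 1.5.

## 2. Preliminaries

### 2.1. Rotation numbers and invariant measures

The following facts are classical [He79]. The rotation number is a continuous, non-decreasing function of the lift. Let $f$ be a homeomorphism whose lift $F$ has irrational rotation number $\rho$. It has a unique invariant probability measure $\mu$. This measure is ergodic and atomless, and it depends weakly continuously on $f$ among such maps.

We identify $\mu$ with a periodic measure on $\mathbb R$. With $H(x)=\int_0^x d\mu$, one has

$$
H\circ F=H+\rho,\qquad \int_{\mathbb T}(F(x)-x)\,\mu(dx)=\rho . \tag{2.1}
$$

In particular, an arc with endpoints $y$ and $f^l(y)$ has mass at least $\|l\rho\|$.

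If $f$ is bi-Lipschitz and $\mu$ has a density $h$, invariance reads $(h\circ f)f'=h$ almost everywhere. Hence, for $\mu$-almost every $x$ and all $k\ge1$,

$$
\log(f^k)'(x)=\log h(x)-\log h(f^k(x)), \tag{2.2}
$$

and all the terms are finite.

### 2.2. Quasi-invariance

Let $\mathcal S\phi=\phi'''/\phi'-\frac32(\phi''/\phi')^2$ be the Schwarzian derivative.

**Theorem 2.1** (Shavgulidze [Sh78]; see [Tr14, BLW24]). *For every $C^3$ diffeomorphism $\phi$ of $\mathbb T$ and every Borel function $\Psi\ge0$ on $\mathcal D$,*

$$
\mathbb E[\Psi(f)]=\mathbb E[\Psi(\phi\circ f)R_\phi(f)],\qquad R_\phi(f)=\exp\Big(\frac1{\sigma^2}\int_{\mathbb T}\mathcal S\phi(f(y))\,f'(y)^2\,dy\Big).
$$

### 2.3. An anticipating change of variables

We need to let $\phi$ depend on an orbit of $f$. As in the general theory of anticipating transformations [Ra74], a Jacobian appears. In our case it is explicit.

Fix $x\in\mathbb T$ and $n\ge1$. Write $x_k=f^k(x)$ and $\mathbf x=\mathbf x(f)=(x_1,\dots,x_n)$.

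**Lemma 2.2.** *Let $\mathbf z\mapsto\phi_{\mathbf z}$ be a continuous map from $\mathbb T^n$ to the $C^3$ diffeomorphisms of $\mathbb T$, such that $\phi_{\mathbf z}(z_k)=z_k$ for $1\le k\le n$. Set*

$$
Tf=\phi_{\mathbf x}\circ f,\qquad D(f)=R_{\phi_{\mathbf x}}(f)\prod_{k=1}^n\phi_{\mathbf x}'(x_k)^{-1}.
$$

*Then $\mathbf x(Tf)=\mathbf x(f)$, and $\mathbb E[\Psi(f)]=\mathbb E[\Psi(Tf)D(f)]$ for every Borel $\Psi\ge0$.*

*Proof.* The first assertion follows by induction along the orbit. For the second, it suffices to treat bounded continuous $\Psi$ that vanish outside a set $\{\sup f'\le L\}$.

Let $\omega\ge0$ be continuous, supported in $[-1,1]$ and of integral one. For small $\varepsilon$, regard $\omega_\varepsilon=\varepsilon^{-1}\omega(\cdot/\varepsilon)$ as a function on $\mathbb T$. With $z_0=x$, integration in the order $z_n,\dots,z_1$ gives

$$
\int_{\mathbb T^n}\prod_{k=1}^n\omega_\varepsilon\big(z_k-f(z_{k-1})\big)\,d\mathbf z=1 .
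$$

Insert this in $\mathbb E[\Psi(f)]$ and apply Theorem 2.1 for each fixed $\mathbf z$. Since $z_k=\phi_{\mathbf z}(z_k)$,

$$
\mathbb E[\Psi(f)]=\mathbb E\int_{\mathbb T^n}\Psi(\phi_{\mathbf z}\circ f)\,R_{\phi_{\mathbf z}}(f)\prod_{k=1}^n\omega_\varepsilon\big(\phi_{\mathbf z}(z_k)-\phi_{\mathbf z}(f(z_{k-1}))\big)\,d\mathbf z .
$$

Make the triangular substitution $z_k=f(z_{k-1})+\varepsilon e_k$, whose Jacobian is $\varepsilon^n$. The maps $\phi_{\mathbf z}$ are uniformly bi-Lipschitz and bounded in $C^3$. The new integrand therefore vanishes unless $|e_k|\le C$ for all $k$ and $\sup f'\le CL$, and it is bounded uniformly in $\varepsilon$.

As $\varepsilon\to0$ we have $\mathbf z\to\mathbf x$, and the integrand tends to

$$
\Psi(Tf)\,R_{\phi_{\mathbf x}}(f)\prod_{k=1}^n\omega\big(\phi'_{\mathbf x}(x_k)e_k\big).
$$

Dominated convergence and integration in $e_1,\dots,e_n$ finish the proof. $\square$

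## 3. The derivative of the rotation number

Assumption 1.2 is in force throughout this section. We extend $\rho$ continuously by constants outside $I$ and put $\Theta=|\rho(I)|$.

### 3.1. Counting overtakings

For $\lambda\in A$, let $\nu_\lambda$ be the image of $\mu_\lambda$ under $x\mapsto u=x-\lambda/2$. Define a measure on the plane, periodic in $u$, by

$$
m(du,d\lambda)=\mathbf 1_A(\lambda)\,\nu_\lambda(du)\,d\lambda .
$$

For $z=(u,\lambda)$, consider the truncated double cone

$$
C(z,r)=\{(u',\lambda'):2|u'-u|\le|\lambda'-\lambda|\le r\},
$$

whose area is $r^2$.

**Lemma 3.1.** *For $\lambda\in A$ and $0<r<1$,*

$$
\int_{\mathbb T}m\big(C((u,\lambda),r)\big)\,\nu_\lambda(du)\le\int_{-r}^r|\rho(\lambda+t)-\rho(\lambda)|\,dt . \tag{3.1}
$$

*Consequently,*

$$
\int_{\mathbb T\times\mathbb R}m(C(z,r))\,m(dz)\le\Theta r^2 . \tag{3.2}
$$

*Proof.* Take $\lambda<\lambda'=\lambda+t$, both in $A$, and let $H$ be the distribution function of $\mu_\lambda$. By (2.1) and Assumption 1.2,

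$$
H(F_{\lambda'}(x))-H(x)-\rho(\lambda)=\mu_\lambda[F_\lambda(x),F_{\lambda'}(x)]\ge\mu_\lambda[F_{\lambda'}(x)-t,F_{\lambda'}(x)] .
$$

Integrate against $\mu_{\lambda'}$. As $H-\mathrm{id}$ is periodic, invariance and (2.1) show that the left side integrates to $\rho(\lambda')-\rho(\lambda)$. Using invariance on the right, and then Fubini's theorem,

$$
\rho(\lambda')-\rho(\lambda)\ge\int_{\mathbb T}\mu_\lambda[y-t,y]\,\mu_{\lambda'}(dy)=\int_{\mathbb T}\mu_{\lambda'}[x,x+t]\,\mu_\lambda(dx).
$$

In the variable $u$ this says that, for $\lambda,\lambda+t\in A$ and either sign of $t$,

$$
\int_{\mathbb T}\nu_{\lambda+t}\big[u-|t|/2,\,u+|t|/2\big]\,\nu_\lambda(du)\le|\rho(\lambda+t)-\rho(\lambda)| .
$$

Integration in $t$ gives (3.1). Then (3.2) follows from $\int_{\mathbb R}|\rho(\lambda+t)-\rho(\lambda)|\,d\lambda=\Theta|t|$. $\square$

### 3.2. From cones to squares

The next lemma adapts the two-cone covering argument of Besicovitch and Federer; see [Ma95, Lemma 15.14].

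**Lemma 3.2.** *Let $E$ be a Borel subset of a square of side $\delta$ with sides parallel to the axes. Suppose that $m(C(z,r))\le2K\delta r$ for all $z\in E$ and $0<r\le\delta$. Then $m(E)\le60K\delta^2$.*

*Proof.* By inner regularity we may assume that $E$ is compact. For $z=(u,\lambda)\in E$, set

$$
r(z)=\max\{|\lambda'-\lambda|:(u',\lambda')\in E,\ 8|u'-u|\le|\lambda'-\lambda|\}\in[0,\delta].
$$

Any two points of $\{r=0\}$ satisfy $|\lambda'-\lambda|\le8|u'-u|$. This set thus lies in the graph $\Gamma$ of a Lipschitz function $\lambda=g(u)$ on a compact interval. By Banach's indicatrix theorem, $g^{-1}(\lambda)$ is finite for almost every $\lambda$. The measures $\nu_\lambda$ have no atoms, so $m(\Gamma)=0$.

Now suppose $r=r(z)>0$. Let $z'=(u',\lambda')$ attain the maximum, and put $U_z=(u-r/8,u+r/8)$. Consider $z''=(u'',\lambda'')\in E$ with $u''\in U_z$. The maximality of $r$ forces $|\lambda''-\lambda|\le r$, and there are two cases.

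- If $|\lambda''-\lambda|\ge r/2$, then $z''\in C(z,r)$.
- Otherwise $r/2\le|\lambda''-\lambda'|\le\min(2r,\delta)$ and $|u''-u'|\le r/4$, so that $z''\in C(z',\min(2r,\delta))$.

It follows that

$$
m\big(E\cap(U_z\times\mathbb R)\big)\le6K\delta r=24K\delta\,|U_z| .
$$

Let $E'\subset E\setminus\Gamma$ be compact. Its projection on the $u$-axis is covered by finitely many intervals $U_z$. In a minimal subcover no point belongs to more than two of them. They all lie in an interval of length $5\delta/4$, so their lengths add up to at most $5\delta/2$. Hence $m(E')\le60K\delta^2$, and we take the supremum over $E'$. $\square$

### 3.3. Proof of Theorem 1.4

Fix $K>0$ and let $1/\delta\ge2$ be an integer. Put

$$
E_\delta=\{z:\ m(C(z,2^{-j}\delta))\le K2^{-j}\delta^2\ \text{ for all }j\ge0\}.
$$

By (3.2) and Markov's inequality, the complement of $E_\delta$ in $\mathbb T\times\mathbb R$ has mass at most $\sum_{j\ge0}\Theta2^{-j}/K=2\Theta/K$. Lemma 3.2 applies to the intersection of $E_\delta$ with each square $Q$ of the $\delta$-grid. For continuous, compactly supported $\varphi:\mathbb T\times\mathbb R\to[0,1]$, we obtain

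$$
\int\varphi\,dm\le\frac{2\Theta}K+60K\sum_Q\delta^2\sup_Q\varphi .
$$

As $\delta\to0$, the sum tends to $\int\varphi\,du\,d\lambda$. Therefore $m(O)\le2\Theta/K+60K|O|$ for every open set $O\subset\mathbb T\times\mathbb R$. A Lebesgue null set thus has mass at most $2\Theta/K$ for every $K$, and so $m$ has a density $p$. Testing against a countable dense family of continuous functions of $u$ shows that $\nu_\lambda=p(u,\lambda)\,du$ for almost every $\lambda\in A$.

By Lebesgue's differentiation theorem, $r^{-2}m(C(z,r))\to p(z)$ almost everywhere. Also, the monotone function $\rho$ has a finite derivative almost everywhere. Dividing (3.1) by $r^2$ and applying Fatou's lemma gives

$$
\int_{\mathbb T}p(u,\lambda)^2\,du\le\rho'(\lambda)\qquad\text{for almost every }\lambda\in A .
$$

The lower bound in (1.3) is the Cauchy–Schwarz inequality.

Finally, $\rho$ pushes its Stieltjes measure forward to Lebesgue measure on $\rho(I)$. Hence

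$$
|A\cap\rho^{-1}(N)|\le\int_{\rho^{-1}(N)}\rho'(\lambda)\,d\lambda\le|N\cap\rho(I)| . \qquad\square
$$

## 4. Norris' argument: locking by Gaussian noise

We return to the random map (1.1). In the first two subsections, $x\in\mathbb T$ and $\eta\in(0,1/4)$ are fixed and $n$ is large. Constants may depend on $\eta$ and $\sigma$, but not on $n$ or $f$.

### 4.1. Moving the delayed copies

Choose $\psi\in C_c^\infty((-\eta,\eta))$ with $\psi(0)=0$ and $\psi'(0)=1$. Choose also a continuous function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,2\eta]$ and to $1$ on $[3\eta,\infty)$. For $\mathbf z\in\mathbb T^n$, define

$$
\Delta_k(\mathbf z)=\min_{i\ne k}\|z_i-z_k\|,\qquad c_k=\chi(n\Delta_k(\mathbf z)),\qquad v_{\mathbf z}(y)=\frac1{n^2}\sum_{k=1}^nc_k\,\psi\big(n(y-z_k)\big),
$$

where $y-z_k$ is represented in $[-1/2,1/2)$. The numbers $\Delta_k$ take the place of the minimal gap between delays in [CE16].

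If $c_k\ne0$, the window of radius $\eta/n$ around $z_k$ is disjoint from all the other windows. Consequently

$$
v_{\mathbf z}(z_k)=0,\qquad v_{\mathbf z}'(z_k)=\frac{c_k}n,\qquad \sup|v_{\mathbf z}^{(j)}|\le Cn^{j-2}\quad(0\le j\le3). \tag{4.1}
$$

For large $n$, both families $\mathrm{id}\pm v_{\mathbf z}$ satisfy the hypotheses of Lemma 2.2. Let $D_n^\pm$ be the corresponding densities, and set

$$
T_nf=(\mathrm{id}+v_{\mathbf x(f)})\circ f .
$$

By (4.1), $d(T_nf,f)\le C/n$.

**Lemma 4.1.** *Let $Z_n$ be Borel functions on $\mathcal D$ that converge to a finite limit at every point of a Borel set $G$. Then $\mathbf 1_G(f)\,\big(Z_n(T_nf)-Z_n(f)\big)\to0$ in probability.*

*Proof.* The unbounded terms of the two Schwarzian derivatives cancel:

$$
\mathcal S(\mathrm{id}+v)+\mathcal S(\mathrm{id}-v)=-\frac{2v'v'''}{1-v'^2}-\frac32\,v''^2\Big(\frac1{(1+v')^2}+\frac1{(1-v')^2}\Big).
$$

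By (4.1), the right side is bounded uniformly in $n$ and $\mathbf z$. The two Jacobian factors have product $\prod_k(1-c_k^2/n^2)^{-1}\ge1$. We thus have the pathwise bound

$$
D_n^+(f)\,D_n^-(f)\ge W(f)^{-1},\qquad W(f)=\exp\Big(C\int_{\mathbb T}f'^2\Big)<\infty .
$$

Since $\mathbb E[D_n^-]=1$, Markov's inequality gives

$$
\mathbb P(D_n^+<K^{-2})\le\tau(K):=K^{-1}+\mathbb P(W>K),
$$

and $\tau(K)\to0$ as $K\to\infty$. By Lemma 2.2, every Borel set $N\subset\mathcal D$ then satisfies

$$
\mathbb P(T_nf\in N)\le\tau(K)+K^2\,\mathbb P(N). \tag{4.2}
$$

Let $Y_n$ be any sequence of Borel functions converging in probability. Given $\varepsilon$ and $K$, choose a Lipschitz function $Y$ on $\mathcal D$ such that $\mathbb P(|Y_n-Y|>\varepsilon)\le K^{-3}$ for all large $n$. As $Y(T_nf)-Y(f)\to0$ uniformly, (4.2) yields

$$
\limsup_n\mathbb P\big(|Y_n(T_nf)-Y_n(f)|>3\varepsilon\big)\le K^{-3}+\tau(K)+K^{-1}.
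$$

Hence $Y_n(T_nf)-Y_n(f)\to0$ in probability. The choice $Y_n=\mathbf 1_G$ shows that $\mathbb P(f\in G,\ T_nf\notin G)\to0$. The choice $Y_n=\mathbf 1_GZ_n$ then gives the result. $\square$

### 4.2. The delayed copies do not cancel

Write $S_k(f)=\log(f^k)'(x)$. We consider two events.

- $G(x)$: the measures $\frac1n\sum_{k=1}^n\delta_{S_k}$ converge weakly to a probability measure on $\mathbb R$.
- $\Sigma_n(x)$: at least $3n/4$ of the indices $1\le k\le n$ satisfy $\Delta_k(\mathbf x(f))\ge3\eta/n$.

Both are jointly Borel in $(f,x)$. The next lemma plays the part that Norris' lemma plays in [CE16]. Deducing fluctuations from a perturbation of bounded cost is a method in the spirit of Mermin and Wagner; see [Ch19].

**Lemma 4.2** (Non-cancellation). *As $n\to\infty$, $\mathbb P(G(x)\cap\Sigma_n(x))\to0$.*

*Proof.* The averages $Z_n=\frac1n\sum_{k=1}^n\arctan S_k$ converge on $G(x)$. The transformation $T_n$ preserves $x_1,\dots,x_n$, so the chain rule and (4.1) give

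$$
S_k(T_nf)=S_k(f)+\sum_{j=1}^k\log\Big(1+\frac{c_j}n\Big),\qquad1\le k\le n .
$$

The last sum is always non-negative. On $\Sigma_n(x)$ and for $k\ge n/2$, at least $n/4$ of its coefficients $c_j$ equal one, so the sum is at least $1/8$. Put $\gamma(s)=\arctan(s+1/8)-\arctan s>0$. On $\Sigma_n(x)$,

$$
Z_n(T_nf)-Z_n(f)\ge\frac1n\sum_{n/2\le k\le n}\gamma(S_k(f)).
$$

On $G(x)$, the right side converges to half the integral of $\gamma$ against the limiting measure, which is strictly positive. The left side tends to zero in probability on $G(x)$, by Lemma 4.1. The claim follows. $\square$

### 4.3. Proof of Theorem 1.3

Let $\mathcal I\subset\mathcal D$ be the set of maps with irrational rotation number, and suppose that $\mathbb P(\mathcal I)>0$.

Given $B$, the maps (1.1) form a family satisfying Assumption 1.2, with $I=[0,1]$ and $|\rho(I)|=1$. By Theorem 1.4 and Fubini's theorem, the invariant measure $\mu_f$ is absolutely continuous for almost every $f\in\mathcal I$. Furthermore,

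$$
\mathbb P(f\in\mathcal I,\ \rho(f)\in N)\le|N|\qquad\text{for every Borel set }N\subset\mathbb T. \tag{4.3}
$$

For $f\in\mathcal I$, let $h_f^*(y)=\sup_{0<r<1/2}r^{-1}\mu_f[y-r,y+r]$. For an integer $K\ge1$, let $\Gamma_K$ be the Borel set of pairs $(f,x)$ such that

$$
f\in\mathcal I\cap G(x),\qquad\liminf_n\frac1n\#\{1\le k\le n:h_f^*(f^k(x))\le K\}>\frac34 .
$$

Suppose that $\mu_f$ is absolutely continuous. By (2.2) and Birkhoff's theorem, $f\in G(x)$ for $\mu_f$-almost every $x$. The maximal function $h_f^*$ is finite almost everywhere, so $\mu_f(h_f^*\le K)>3/4$ for some $K$. By Birkhoff's theorem again, $(f,x)\in\Gamma_K$ for $\mu_f$-almost every $x$, hence for a set of $x$ of positive Lebesgue measure. We can therefore fix $K$ with

$$
b:=(\mathbb P\otimes\mathrm{Leb})(\Gamma_K)>0 .
$$

Take $\eta=b/(12K)$, and let $Q_n$ be the event that $\|l\rho(f)\|>3K\eta/n$ for all $1\le l\le n$. By (4.3),

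$$
\mathbb P(\mathcal I\setminus Q_n)\le6K\eta=b/2 .
$$

Let $f\in\mathcal I\cap Q_n$ and suppose $h_f^*(x_k)\le K$. The arc of radius $3\eta/n$ around $x_k$ has mass at most $3K\eta/n$. By the remark following (2.1), it contains no other point $x_i$ with $1\le i\le n$. Thus $\Delta_k\ge3\eta/n$, and we conclude that

$$
\liminf_n\int_{\mathbb T}\mathbb P\big(G(x)\cap\Sigma_n(x)\big)\,dx\ge b/2 .
$$

By Lemma 4.2 and dominated convergence, this integral tends to zero. The contradiction proves that $\mathbb P(\mathcal I)=0$, so $f$ almost surely has a periodic orbit.

Hyperbolicity is known from [Tr14], and we include the short argument. Fix $B$ and integers $p$ and $q\ge1$. Since $\partial_\lambda F_\lambda^q\ge1$, the equation $F_\lambda^q(x)=x+p$ defines a $C^1$ function $\lambda=\Lambda(x)$. Its derivative vanishes exactly when $(F^q_{\lambda})'(x)=1$. By Sard's theorem in dimension one, its critical values form a null set. A countable union over $p$ and $q$ completes the proof. $\square$

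### 4.4. Proof of Theorem 1.5

Let $F_\lambda=F+\lambda$ for $\lambda\in[0,1]$, and suppose that $a=|A|>0$. Let $\mathcal B$ be the set of breaks and $V$ the total variation of $\log F'$ on $\mathbb T$. Put $L=\sup|F''/F'|$ and $\kappa=(1+e^{-V})^{-1}$. Fix a break $b_0$, at which $\log F'$ jumps by $\beta\ne0$.

For $\lambda\in A$, write $f$, $\mu$ and $\alpha$ for the circle map, its invariant measure and its rotation number. We use three facts from Denjoy's theory, valid for maps with breaks [He79, Chapter VI].

- The distribution function $H$ of $\mu$ is a homeomorphism conjugating $f$ to the rotation by $\alpha$.
- If $q$ is a continued fraction denominator of $\alpha$, then $|\log(f^{\pm q})'|\le V$.
- If the arcs $J,\dots,f^{j-1}(J)$ have disjoint interiors, then $\log(f^j)'$ oscillates by at most $V$ on $J$.

**Step 1: choice of scales.** Let $M=16/a$ and $M_i=2^iM$. Fix $i_0\ge1$ so large that

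$$
2e^V(\#\mathcal B)^2\sum_{i\ge i_0}\kappa^{i-1}(1+\log M_{i+1})\le\frac a4,\qquad L\kappa^{i_0-1}\le\frac{|\beta|}2 . \tag{4.4}
$$

Given $n$, define $K_0=nM_1\cdots M_{i_0}$ and $K_i=K_{i-1}/M_i$, so that $K_{i_0}=n$. Put $s=1/K_0$. The product $ns$ is a positive constant.

For $K\ge1$, let $\delta(K)=\min_{1\le l\le K}\|l\alpha\|$. This is at most $1/K$, and it is attained at a continued fraction denominator. Call $\lambda\in A$ *regular* if

$$
\delta(K_i)\ge2/K_{i-1}\qquad\text{for all }i\ge1\text{ with }K_i\ge1 .
$$

By (1.4), the other parameters in $A$ have measure at most $\sum_{i\ge1}4/M_i=a/4$.

**Step 2: short chains.** Let $\lambda$ be regular, and let $J$ be an arc with $\mu(J)\le s$. We claim that

$$
\sum_{0\le j\le K_i}|f^j(J)|\le\kappa^{i-1}\qquad\text{whenever }i\ge1\text{ and }K_i\ge1, \tag{4.5}
$$

and that the arcs in this sum have disjoint interiors.

Let $I_i(y)$ be the arc with left endpoint $y$ and mass $\delta(K_i)=\|q\alpha\|$. One of the maps $f^{\pm q}$ sends it onto the adjacent arc of the same mass on its right. If $K_{i+1}\ge1$, both arcs lie in $I_{i+1}(y)$, because $2\delta(K_i)\le2/K_i\le\delta(K_{i+1})$. Hence $|I_i(y)|\le\kappa|I_{i+1}(y)|$.

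If $y$ is the left endpoint of $J$, then $f^j(J)\subset I_1(f^j(y))$. It follows that $|f^j(J)|\le\kappa^{i-1}|I_i(f^j(y))|$. The arcs $I_i(f^j(y))$, $0\le j\le K_i$, have disjoint interiors, and the claim follows.

**Step 3: the shifted breaks stay apart.** Call a regular $\lambda$ *resonant* if, for some $b,b'\in\mathcal B$ and $1\le k\le n$, the points $f^k(b)$ and $b'$ bound an arc of mass at most $s$. Choose $i\ge i_0$ with $K_{i+1}<k\le K_i$.

Suppose that, for suitable lifts, $b'=F_\lambda^k(b^*)$, where $J=[b,b^*]$ has positive mass at most $s$. The opposite orientation is symmetric, and the case $b^*=b$ needs no estimate. Let $\varepsilon>0$ solve $F_{\lambda+\varepsilon}^k(b)=b'$. The points

$$
w_j=F_\lambda^{-j}\big(F_{\lambda+\varepsilon}^j(b)\big),\qquad0\le j\le k,
$$

increase from $b$ to $b^*$, and $F_\lambda^j(w_j)-F_\lambda^j(w_{j-1})=\varepsilon$. Bounded distortion, the Cauchy–Schwarz inequality and (4.5) give

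$$
1=\sum_{j=1}^k\frac{w_j-w_{j-1}}{|J|}\ge e^{-V}\varepsilon\sum_{j=1}^k\frac1{|f^j(J)|}\ge\frac{e^{-V}\varepsilon k^2}{\kappa^{i-1}} .
$$

So $\lambda$ lies within $e^V\kappa^{i-1}k^{-2}$ of a solution $\lambda'$ of $F_{\lambda'}^k(b)=b'\pmod 1$. There are $k$ such solutions modulo one. Moreover,

$$
\sum_{K_{i+1}<k\le K_i}\frac1k\le1+\log M_{i+1}.
$$

By (4.4), the resonant parameters have measure at most $a/4$.

**Step 4: the jumps do not cancel.** For each $n$, the regular non-resonant parameters have measure at least $a/2$. The same lower bound holds for the set of parameters which are regular and non-resonant for infinitely many $n$. By Theorem 1.4, we can fix one of them for which $\mu$ has a density $h$.

Put $g=\log h\circ H^{-1}$. By (2.2), for almost every $t$,

$$
P_n(t):=\log(f^n)'(H^{-1}(t))=g(t)-g(t+n\alpha).
$$

Translation is continuous in measure and $s\to0$. Therefore $P_n(t+s)-P_n(t)\to0$ in measure as $n\to\infty$.

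Take a large $n$ for which $\lambda$ is regular and non-resonant. Consider those $t$ for which the arc $J=H^{-1}[t,t+s]$ has an iterate $f^j(J)$, $0\le j<n$, containing $b_0$ in its interior. Since $\delta(n)\ge s$, these $t$ form a set of measure $ns$.

By non-resonance, no other iterate $f^l(J)$ with $0\le l<n$ contains a break. For large $n$, the arc $f^j(J)$ contains no second break either, since $\mu$ has full support. By (4.5) and (4.4),

$$
|P_n(t+s)-P_n(t)-\beta|\le L\sum_{l=0}^{n-1}|f^l(J)|\le|\beta|/2 .
$$

As $ns$ is a positive constant, this contradicts the convergence in measure. Hence $|A|=0$.

Finally, a break is periodic for only countably many $\lambda$. For periodic orbits that avoid the breaks, the Sard argument of Subsection 4.3 applies locally and gives hyperbolicity for almost every $\lambda$. $\square$

## References

[Ar61] V. I. Arnold, *Small denominators I. Mappings of the circle onto itself*, Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961).

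[BLW24] R. Bauerschmidt, I. Losev and P. Wildemann, *Probabilistic definition of the Schwarzian field theory*, arXiv:2406.17068.

[CE16] R. Chhaibi and I. Ekren, *The Hörmander condition for delayed stochastic differential equations*, arXiv:1610.05229.

[Ch19] S. Chatterjee, *A general method for lower bounds on fluctuations of random variables*, Ann. Probab. 47 (2019).

[DS83] P. Deift and B. Simon, *Almost periodic Schrödinger operators III. The absolutely continuous spectrum in one dimension*, Comm. Math. Phys. 90 (1983).

[Gh21] S. Ghazouani, *Teichmüller dynamics, dilation tori and piecewise affine circle homeomorphisms*, Comm. Math. Phys. 383 (2021).

[GS93] J. Graczyk and G. Świątek, *Singular measures in circle dynamics*, Comm. Math. Phys. 157 (1993).

[He77] M. R. Herman, *Mesure de Lebesgue et nombre de rotation*, in Geometry and Topology, Lecture Notes in Math. 597, Springer, 1977.

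[He79] M. R. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).

[HP13] M. Hairer and N. S. Pillai, *Regularity of laws and ergodicity of hypoelliptic SDEs driven by rough paths*, Ann. Probab. 41 (2013).

[Kh05] D. Khmelev, *Rational rotation numbers for homeomorphisms with several break-type singularities*, Ergodic Theory Dynam. Systems 25 (2005).

[Ko84] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.

[KV91] K. M. Khanin and E. B. Vul, *Circle homeomorphisms with weak discontinuities*, Adv. Soviet Math. 3 (1991).

[Ma95] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[MM91] M.-P. Malliavin and P. Malliavin, *An infinitesimally quasi-invariant measure on the group of diffeomorphisms of the circle*, in Special Functions, Springer, 1991.

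[Ra74] R. Ramer, *On nonlinear transformations of Gaussian measures*, J. Funct. Anal. 15 (1974).

[Sh78] E. T. Shavgulidze, *An example of a measure quasi-invariant under the action of the diffeomorphism group of the circle*, Funct. Anal. Appl. 12 (1978).

[Sw88] G. Świątek, *Rational rotation numbers for maps of the circle*, Comm. Math. Phys. 119 (1988).

[Tr14] M. Triestino, *Généricité au sens probabiliste dans les difféomorphismes du cercle*, Ensaios Matemáticos 27 (2014).

[Ts92] M. Tsujii, *Rotation number and one-parameter families of circle diffeomorphisms*, Ergodic Theory Dynam. Systems 12 (1992).
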